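\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill $\square$\medskip}

\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\fm{{\mathfrak m}}
\def\cO{{\mathcal O}}
\def\cF{{\mathcal F}}
\def\sD{{\sf D}}
\def\Gr{{\sf Gr}}
\def\qgr{\operatorname{\sf qgr}}
\def\Hom{\operatorname{Hom}}
\def\uHom{\operatorname{\underline{Hom}}}
\def\uExt{\operatorname{\underline{Ext}}}
\def\Tor{\operatorname{Tor}}
\def\GKdim{\operatorname{GKdim}}
\def\Proj{\operatorname{Proj}}
\def\rank{\operatorname{rank}}

\begin{document}

\title{The Auslander property for non-commutative threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

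\begin{abstract}
It is a long-standing question whether a noetherian Artin-Schelter regular algebra must be Auslander regular and Cohen-Macaulay. Artin, Tate and Van den Bergh proved this in dimension three. We prove it when the global dimension and the Gelfand-Kirillov dimension are four, and hence for every quantum $\PP^3$. We also prove it when both dimensions are five and there is a regular normal element. These results follow from a version of Grothendieck's vanishing and non-vanishing theorems for local cohomology. It holds for every graded quotient of a noetherian regular algebra whose Gelfand-Kirillov dimension and local cohomological dimension are at most four, and it requires no polynomial identity, normal element or point module. The method includes a parity argument for Cohen-Macaulay modules that Smith and Van den Bergh used for non-commutative quadric surfaces.
\end{abstract}

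\maketitle

\section{Introduction}

\subsection{}
A graded module over a polynomial ring has two dimensions. One is the rate of growth of its Hilbert function, and the other is the largest $i$ for which its $i^{\rm th}$ local cohomology is non-zero. Grothendieck's vanishing and non-vanishing theorems say that they agree.

Let $S$ be a noetherian Artin-Schelter regular algebra of global dimension $n$. The corresponding statement is that $S$ is {\sf Cohen-Macaulay}:
$$
j(M)+\GKdim M=n, \qquad \hbox{where } j(M):=\inf\{i \mid \uExt^i_S(M,S)\ne 0\},
$$
for all non-zero finitely generated graded modules $M$. Its companion is the {\sf Auslander property}, which says that $j(N)\ge i$ for every submodule $N$ of $\uExt^i_S(M,S)$. Whether regular algebras always have these properties is one of the basic questions about them; see \cite{Lev} and the survey \cite{Rog}. This paper answers it in dimension four.

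\subsection{}
The answer is yes in dimension at most three \cite{ATV}, \cite{Lev}. In higher dimensions it is known for PI algebras \cite{StZ}, for algebras with enough normal elements \cite{Z}, for the Sklyanin algebras \cite{TV}, and for many explicit four-dimensional families, such as those in \cite{LPWZ} and \cite{ZZ}. The result closest to ours is due to Smith and Van den Bergh \cite[Sect.~6]{SV}. They treat a quantum $\PP^3$ that contains an integral quadric cut out by a central element.

All these arguments use some extra structure, so work on general quantum $\PP^3$s has had to take the two properties as hypotheses. A recent instance is condition $(*)$ of Mori, Ueyama and Wu \cite[Sect.~3]{MUW}, who remark that they know no algebra for which it fails.

\subsection{}
Our main result, Theorem \ref{thm.main}, concerns an arbitrary graded quotient $A$ of a noetherian regular algebra. Suppose that $\GKdim A\le 4$ and that $H^i_\fm(A)=0$ for $i>4$, so that $\Proj A$ has dimension at most three in both senses. We show that for every non-zero finitely generated graded $A$-module $M$,
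$$
\max\{i \mid H^i_\fm(M)\ne 0\}=\GKdim M
\qquad\hbox{and}\qquad
\GKdim H^i_\fm(M)^*\le i \ \hbox{ for all $i$.}
$$
Hence the balanced dualizing complex of $A$ is graded Auslander in the sense of Yekutieli and Zhang \cite{YZ}.

It follows that every noetherian regular algebra of global dimension and GK-dimension four is Auslander regular and Cohen-Macaulay. The same is true when both dimensions are five and there is a regular normal element (Corollary \ref{cor.regular}). We do not settle the question for a five-dimensional algebra with no normal element. The obstacle is described in section \ref{sect.five}.

\subsection{}
Part of the method comes from \cite{SV}, whose subject is the smoothness of non-commutative quadric surfaces. Such a surface may have too few points for anything to be checked locally, and Smith and Van den Bergh use Cohen-Macaulay modules instead. One of our ideas has a parallel in their work, and we borrow another from them.

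The parallel is that a graded object of GK-dimension one amounts to finite dimensional linear algebra on which the degree shift can be inverted. In \cite[Sect.~5]{SV}, which builds on \cite{BEH}, the object is the Koszul dual $A^!$ of the quadric. A central element $w$ inverts the shift, and the linear algebra is the Clifford algebra $A^![w^{-1}]_0$. We have no central element, and therefore no Clifford algebra. Proposition \ref{prop.GK1} shows that the shift can be inverted all the same, in the sense that a module of GK-dimension one can be continued indefinitely into negative degrees. Recurrence in the Zariski topology replaces the periodicity supplied by $w$.

The borrowed idea is that the depth and the GK-dimension of a Cohen-Macaulay module have the same parity \cite[Lemma 6.3]{SV}. As there, and as in \cite[Sect.~4]{ATV}, we combine this with the double-Ext spectral sequence.

\subsection{}
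For a surface, parity is enough. For a threefold it leaves two kinds of module to be excluded: those that grow like a point and have the cohomology of a surface, and those that grow like a surface and have the cohomology of a point. Section \ref{sect.GK1} deals with the first kind. Section \ref{sect.depth1} deals with the second, using a bound on slopes reminiscent of Grothendieck's lemma on quotients of a fixed sheaf.

Section \ref{sect.ausl} proves the main theorem. Its induction over prime factor rings follows the pattern of \cite{StZ}, \cite{Z} and \cite{YZ}. Section \ref{sect.appl} contains the applications.

\section{Preliminaries}

{\it Throughout, $k$ is a field, $S$ is a two-sided noetherian Artin-Schelter regular connected graded $k$-algebra, and $A$ is a graded quotient of $S$. Modules are graded and, unless we say otherwise, finitely generated. Every statement about modules is made for both left and right modules.}

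\medskip

Regularity means that $S$ has finite global dimension $n$ and that, on both sides, $\uExt^i_S(k,S)$ is zero for $i\ne n$ and is $k(\ell)$ for $i=n$. We do not assume that $S$ is generated in degree one. We write $\fm=A_{\ge 1}$, and $V^*$ for the graded $k$-dual of $V$.

\subsection{Hilbert series}\label{sect.hilb}
By \cite[Sect.~2]{SZ}, $H_S(t)=p(t)^{-1}$ where $p(t)\in\ZZ[t]$ and every zero of $p$ is a root of unity. The Hilbert series of a module $M$ lies in $p(t)^{-1}\ZZ[t,t^{-1}]$, and $\GKdim M$ is the order of its pole at $t=1$. We put $\GKdim 0=-\infty$. A module has GK-dimension at most one if and only if its Hilbert function is bounded.

When $\GKdim M\le r$ we define
$$
e_r(M):=\lim_{t\uparrow 1}\,(1-t)^rH_M(t).
$$
This number is additive on exact sequences and lies in a fixed discrete subgroup of $\mathbb Q$. It is non-negative, and is positive exactly when $\GKdim M=r$.

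A module of GK-dimension $r$ is {\sf $r$-critical} if all its proper quotients have smaller GK-dimension. Its non-zero submodules are then $r$-critical too. By the noetherian condition every module of GK-dimension $r$ has an $r$-critical quotient. Induction on $e_r$ shows that a module of GK-dimension at most $r$ has a finite filtration in which each factor is $r$-critical or has GK-dimension less than $r$.

\subsection{Local cohomology}
The local cohomology modules $H^i_\fm(M)=\varinjlim\uExt^i_A(A/A_{\ge m},M)$ are the same whether computed over $A$ or over $S$ \cite[Lemma 8.2]{AZ}. Put $\Gamma_*M:=\varinjlim\uHom_A(A_{\ge m},M)$. This module need not be finitely generated. It has no non-zero finite dimensional submodule, and there is an exact sequence
\begin{equation}\label{eq.Gamma}
0\to H^0_\fm(M)\to M\to \Gamma_*M\to H^1_\fm(M)\to 0.
\end{equation}

The algebra $A$ has a balanced dualizing complex $R$; see \cite[Sect.~8]{AZ}, \cite[Thm.~6.3]{VdB} and \cite[Sect.~4]{YZ}. This is a bounded complex of bimodules whose cohomology is finitely generated on each side. The functors $D={\rm R}\uHom(-,R)$ are mutually inverse dualities between the bounded derived categories of right and left modules. Local duality says that
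$$
K^iM:=H^{-i}(DM)\cong H^i_\fm(M)^*.
$$
Thus $K^iM$ is a finitely generated module on the other side. An exact sequence $0\to M'\to M\to M''\to 0$ gives an exact sequence
$$
\cdots\to K^iM''\to K^iM\to K^iM'\to K^{i-1}M''\to\cdots .
$$

The module $K^0M$ is finite dimensional, and it vanishes if and only if $M$ has no non-zero finite dimensional submodule. If $M$ is finite dimensional, then $K^iM=0$ for $i\ne 0$. So replacing $M$ by $M/H^0_\fm(M)$ does not change $K^iM$ for $i\ge 1$.

We say that $M\ne0$ is {\sf Cohen-Macaulay of depth $d$} if $K^iM=0$ for all $i\ne d$.

\subsection{Parity}
The next lemma is standard; compare \cite[Sect.~2]{ATV}. Part (3) is \cite[Lemma 6.3]{SV}.

\begin{lemma}\label{lem.parity}
Let $M$ be a module.
\begin{enumerate}
\item $H_M(t^{-1})=\sum_i(-1)^iH_{K^iM}(t)$ as rational functions.
\item If $M$ and all the $K^iM$ have GK-dimension at most $r$, then
\begin{equation}\label{eq.mult}
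e_r(M)=\sum_i(-1)^{r-i}e_r(K^iM).
\end{equation}
\item If $M$ is Cohen-Macaulay of depth $d$, then $\GKdim M=\GKdim K^dM\equiv d \pmod 2$.
\end{enumerate}
\end{lemma}
\begin{pf}
Write $H_M(t)=q(t)H_S(t)$. Dualizing a finite free resolution of $M$ over $S$ gives
$$
\sum_j(-1)^jH_{\uExt^j_S(M,S)}(t)=q(t^{-1})H_S(t).
$$
For $M=k$ this says that $H_S(t^{-1})=(-1)^nt^\ell H_S(t)$. By local duality over $S$, $K^iM\cong\uExt_S^{n-i}(M,S)(-\ell)$ as graded vector spaces, and (1) follows. Comparing the poles at $t=1$ gives (2) and (3).
\end{pf}

\subsection{The spectral sequence}
The isomorphism $M\cong DDM$ gives a convergent spectral sequence whose second page consists of the modules $K^aK^bM$. We refer to $K^aK^bM$ as the term $(a,b)$. The differentials are
\begin{equation}\label{eq.ss}
d_r:(a,b)\longrightarrow (a-r,\,b-r+1),\qquad r\ge 2,
\end{equation}
and the terms with $a\ne b$ vanish on the limit page.

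\begin{lemma}\label{lem.top}
Let $s\ge 2$, and suppose that $K^bM=0$ for all $b>s$. Put $G=K^sM$. Then $K^0G=K^1G=0$. If $s\ge3$, then $K^2G$ is finite dimensional.
\end{lemma}
\begin{pf}
No non-zero differential arrives at a term $(a,s)$, and none leaves $(0,s)$ or $(1,s)$. These two terms therefore vanish. The only differential that can leave $(2,s)$ is $d_2:K^2G\to K^0K^{s-1}M$. It must be injective if $s\ne 2$.
\end{pf}

\subsection{The condition (G)}
We say that a module $M$ {\sf satisfies (G)} if
$$
\GKdim K^iM\le i \ \hbox{ for all $i\ge0$},\qquad\hbox{and}\qquad K^iM=0\ \hbox{ for all $i>\GKdim M$}.
$$
An algebra satisfies (G) if all its modules do. The long exact sequence shows that an extension of modules satisfying (G) satisfies (G).

\begin{lemma}\label{lem.section}
Let $0\to M'\to M\to M''\to 0$ be exact. Suppose that, for some $a\ge 1$, $M'$ is isomorphic to the twist of $M(-a)$ by a graded automorphism of $A$. If $K^iM\ne0$, then $K^{i-1}M''\ne 0$ and
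$$
\GKdim K^{i-1}M''\ge\GKdim K^iM-1.
$$
\end{lemma}
\begin{pf}
Let $H(t)$ be the Hilbert series of $K^iM$. That of $K^iM'$ is $t^{-a}H(t)$. The cokernel of $K^iM\to K^iM'$ embeds in $K^{i-1}M''$, and its Hilbert series is the sum of $(t^{-a}-1)H(t)$ and a series with non-negative coefficients. Looking at the lowest degree shows that the cokernel is non-zero. Letting $t\uparrow1$ gives the inequality.
\end{pf}

\section{Modules of GK-dimension one}\label{sect.GK1}

\subsection{}
Suppose that $G$ has bounded Hilbert function and that a central element of positive degree acts injectively on it. Inverting that element continues $G$ into negative degrees. We now show that such a continuation exists with no central element.

\begin{proposition}\label{prop.GK1}
If $\GKdim G=1$, then $K^1G$ is infinite dimensional.
\end{proposition}
\begin{pf}
We may assume that $G$ is a right module with no non-zero finite dimensional submodule. Since $G_j=0$ for $j\ll0$, by (\ref{eq.Gamma}) it suffices to show that $(\Gamma_*G)_j\ne0$ for infinitely many negative $j$.

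Choose $b\ge1$ such that $\Tor_1^A(k,k)$ and $\Tor^A_2(k,k)$ vanish in degrees greater than $b$. Fix homogeneous algebra generators $x_1,\ldots,x_s$ of $\fm$ of degree at most $b$, and fix a basis of each $G_i$.

For $m\in\ZZ$, the {\sf window} $W_m$ is the list of dimensions of $G_m,\ldots,G_{m+b-1}$ together with the matrices by which $x_1,\ldots,x_s$ act between these $b$ spaces. Only finitely many lists of dimensions occur. So all the windows are points of one finite disjoint union $\mathbb W$ of affine spaces over $k$. We give $\mathbb W$ the Zariski topology, which is noetherian.

\underline{Step 1.}
For each $J\ge1$ there is a closed subset $C_J\subset\mathbb W$ such that, for all $m$,
$$
W_m\in C_J\quad\Longleftrightarrow\quad\Hom_{\Gr A}(A_{\ge J},G(m-J))\ne0 .
$$

\underline{Proof:}
The module $A/A_{\ge J}$ has a finite filtration with factors $k(-i)$, $0\le i<J$. Also $\Tor_p^A(A_{\ge J},k)\cong\Tor_{p+1}^A(A/A_{\ge J},k)$ for $p\ge 0$. Hence there is a finite presentation
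$$
\bigoplus_\nu A(-\beta_\nu)\to\bigoplus_\mu A(-\alpha_\mu)\to A_{\ge J}\to0
$$
in which all the $\alpha_\mu$ and $\beta_\nu$ lie between $J$ and $J+b-1$. Write each entry of the presentation matrix as a homogeneous polynomial in $x_1,\ldots,x_s$. The Hom group in question is the kernel of the induced map
$$
\bigoplus_\mu G_{m-J+\alpha_\mu}\to\bigoplus_\nu G_{m-J+\beta_\nu}.
$$
All the degrees here lie between $m$ and $m+b-1$. On each component of $\mathbb W$, the matrix of this map is therefore given by polynomial functions, not depending on $m$, evaluated at $W_m$. Let $C_J$ be the locus where that matrix fails to be injective. $\lozenge$

\underline{Step 2.}
Fix $J\ge 1$. Then $W_m\in C_J\cup\cdots\cup C_{J+b-1}$ for all $m\gg0$.

\underline{Proof:}
A non-zero homogeneous element of $G$ generates an infinite dimensional module, and the $x_i$ have degree at most $b$. So among any $b$ consecutive large degrees there is one in which $G$ is non-zero. For $m\gg 0$ we can thus find $J'$ with $J\le J'<J+b$ and a non-zero $u\in G_{m-J'}$. The map $y\mapsto uy$ from $A_{\ge J'}$ to $G(m-J')$ is non-zero, because $uA$ is infinite dimensional. Hence $W_m\in C_{J'}$. $\lozenge$

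\underline{Step 3.}
Let $Z_m$ be the closure of $\{W_i\mid i\ge m\}$. These closed sets decrease, so there is an $m_0$ with $Z_m=Z_{m_0}$ for all $m\ge m_0$. By Steps 1 and 2,
$$
W_{m_0}\in Z_{m_0}\subset C_J\cup\cdots\cup C_{J+b-1}\qquad\hbox{for every $J\ge1$.}
$$
Thus $\Hom_{\Gr A}(A_{\ge J},G(m_0-J))\ne0$ for infinitely many $J$. Since $G$ has no non-zero finite dimensional submodule, this group embeds in $(\Gamma_*G)_{m_0-J}$.
\end{pf}

\begin{corollary}\label{cor.GK1}
If $\GKdim G\le1$ and $K^0G=K^1G=0$, then $G=0$.
\end{corollary}
\begin{pf}
The vanishing of $K^1G$ forces $G$ to be finite dimensional, and then $G^*\cong K^0G=0$.
\end{pf}

\section{Cohen-Macaulay modules of depth one}\label{sect.depth1}

\subsection{Notation and hypotheses}\label{sect.hyp}
In this section $A$ is prime, $A\ne k$, and
\begin{equation}\label{eq.hyp}
\GKdim A\le4\qquad\hbox{and}\qquad H^i_\fm(A)=0\ \hbox{ for } i>4.
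\end{equation}
The second condition says that $R$ has no cohomology in degrees less than $-4$. It implies that $K^iM=0$ for all $M$ and all $i>4$.

By the graded form of Goldie's theorem \cite{GS}, $\fm$ contains a homogeneous regular element. We fix one, $x$, of degree $a$, and put $L:=A/xA$. Since $H_L(t)=(1-t^a)H_A(t)$, we have $\GKdim L\le3$.

\subsection{Critical modules}

\begin{lemma}\label{lem.critical}
If $N$ is $3$-critical, then $\GKdim K^1N\le1$.
\end{lemma}
\begin{pf}
Take $N$ to be a right module, and regard it as a submodule of $\Gamma_*N$. If $Y$ is a non-zero finitely generated submodule of $\Gamma_*N$, then $Y\cap N$ is non-zero and has finite codimension in $Y$. In particular $\GKdim Y=3$.

Fix a finite filtration $0=L_0\subset\cdots\subset L_s=L$ in which each factor is $3$-critical or has GK-dimension at most two. When $\GKdim M=3$, define $f(M)$ by the expansion
$$
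H_M(t)=\frac{e_3(M)}{(1-t)^3}+\frac{f(M)}{(1-t)^2}+\cdots
$$
at $t=1$. Then $f(M(j))=f(M)+je_3(M)$.

\underline{Claim:} for $j\ll0$, right multiplication by $x$ is injective on $(\Gamma_*N)_j$.

\underline{Proof:}
A non-zero element of $(\Gamma_*N)_j$ killed by $x$ gives a non-zero map $L\to(\Gamma_*N)(j)$. Restricting it to the first $L_i$ on which it is non-zero gives a non-zero map from $C:=L_i/L_{i-1}$. The image has GK-dimension three, so $C$ is $3$-critical and the map is injective.

The quotient $N(j)/(C\cap N(j))$ is a proper quotient of $N(j)$, so has GK-dimension at most two. Its Hilbert series differs from $H_{N(j)}(t)-H_C(t)$ by a Laurent polynomial. Therefore
$$
f(N)+je_3(N)-f(C)=e_2\bigl(N(j)/(C\cap N(j))\bigr)\ge0 .
$$
There are only finitely many possibilities for $C$, and $e_3(N)>0$. So $j$ is bounded below. $\lozenge$

For $j\ll0$, (\ref{eq.Gamma}) identifies $(\Gamma_*N)_j$ with the dual of $(K^1N)_{-j}$. The claim now says that $\dim(K^1N)_{i+a}\le\dim(K^1N)_i$ for $i\gg0$. Hence $K^1N$ has bounded Hilbert function.
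\end{pf}

\subsection{Modules with the cohomology of a point}

\begin{proposition}\label{prop.K1}
Suppose that $K^4K^2M=0$ for all modules $M$. Then $\GKdim K^1M\le1$ for all $M$.
\end{proposition}
\begin{pf}
We first check that
\begin{equation}\label{eq.row1}
K^cK^1M=0\qquad\hbox{for all $c\ge2$ and all $M$.}
\end{equation}
We may assume that $K^0M=0$, so that no differential in (\ref{eq.ss}) leaves the term $(c,1)$. The differentials arriving there come from the terms $(c+r,r)$ with $r\ge2$. Since $K^i=0$ for $i>4$, the only possibility is $c=r=2$, and then the source is $K^4K^2M=0$. This proves (\ref{eq.row1}).

Let $F$ be the quotient of $K^1M$ by its largest finite dimensional submodule, and suppose that $F\ne0$. By (\ref{eq.row1}), $F$ is Cohen-Macaulay of depth one. By Lemma \ref{lem.parity}(3) its GK-dimension is odd, and so is $1$ or $3$. We assume that it is $3$ and seek a contradiction.

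Choose a surjection $\phi:F\to N$ with $N$ $3$-critical, and put $G=K^1N$. By Lemma \ref{lem.critical}, $\GKdim G\le1$. By (\ref{eq.row1}) and Lemma \ref{lem.parity}(1),
$$
H_{K^1G}(t)=H_{K^0G}(t)-H_G(t^{-1}),
$$
so $\GKdim K^1G\le1$ too.

Since $K^0N=0$, the complex $DN$ has no cohomology in degrees greater than $-1$. Also $DF\cong(K^1F)[1]$. Hence $D\phi$ factors through the truncation map:
$$
DN\to G[1]\to DF.
$$
Applying $D$ shows that $\phi$ factors as $F\to(DG)[-1]\to N$. Taking cohomology in degree zero, we see that the surjection $\phi$ factors through $K^1G$. This is impossible because $\GKdim N=3$.
\end{pf}

\section{The Auslander property}\label{sect.ausl}

The hypotheses of section \ref{sect.hyp} remain in force until Theorem \ref{thm.main}.

\subsection{Reduction to the top dimension}
Consider the following conditions, each imposed on all modules $M$:
\begin{enumerate}
\item[(P1)] if $\GKdim M\le3$, then $K^4M=0$;
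\item[(P2)] $\GKdim K^iM\le3$ for $i\le3$.
\end{enumerate}
For a regular domain of global dimension and GK-dimension four, both follow at once from the existence of a division ring of fractions. A reader interested only in that case can pass from the next result to section \ref{sect.appl}.

\begin{proposition}\label{prop.reduction}
If {\rm (P1)} and {\rm (P2)} hold, then $A$ satisfies {\rm (G)}.
\end{proposition}
\begin{pf}
The two conditions imply that $K^4K^2M=0$ for all $M$. By Proposition \ref{prop.K1}, $\GKdim K^1M\le1$ for all $M$.

\underline{Step 1.} $\GKdim K^2M\le2$ for all $M$.

\underline{Proof:}
We may assume that $K^0M=0$. Put $N=K^2M$. Then $\GKdim N\le 3$ and $K^4N=0$. No differential arrives at the term $(3,2)$, and the only one that can leave it is $d_2:K^3N\to K^1K^1M$. So this map is injective, and $\GKdim K^3N\le1$. Formula (\ref{eq.mult}) with $r=3$ now reads
$$
e_3(N)=-e_3(K^2N).
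$$
Both multiplicities are non-negative, so both vanish. $\lozenge$

We now know that $\GKdim K^iM\le i$ for all $i$ and all $M$.

\underline{Step 2.} If $\GKdim M\le2$, then $K^3M=0$.

\underline{Proof:}
Since $K^4M=0$, formula (\ref{eq.mult}) with $r=3$ gives $e_3(K^3M)=e_3(M)=0$. So $G:=K^3M$ has GK-dimension at most two. The same reasoning, applied to $G$, shows that $K^4G=0$ and $\GKdim K^3G\le2$. By Lemma \ref{lem.top}, $K^0G=K^1G=0$ and $K^2G$ is finite dimensional. Formula (\ref{eq.mult}) with $r=2$ therefore reads
$$
e_2(G)=-e_2(K^3G).
$$
Hence $\GKdim G\le1$, and $G=0$ by Corollary \ref{cor.GK1}. $\lozenge$

\underline{Step 3.} If $\GKdim M\le1$, then $K^2M=0$.

\underline{Proof:}
By (P1) and Step 2, $K^4M=K^3M=0$. Formula (\ref{eq.mult}) with $r=2$ gives $e_2(K^2M)=e_2(M)=0$. So $G:=K^2M$ has GK-dimension at most one. By Lemma \ref{lem.top}, $K^0G=K^1G=0$, and $G=0$ by Corollary \ref{cor.GK1}. $\lozenge$

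Finally, $K^1M=0$ when $M$ is finite dimensional.
\end{pf}

\subsection{The generic point}
Put $g=\GKdim A$, and call a module {\sf small} if its GK-dimension is less than $g$. Let $Q$ be the ring obtained by inverting the homogeneous regular elements of $A$. It is graded simple and graded artinian \cite{GS}, and it is flat over $A$ on both sides.

A right module $M$ is small if and only if $M\otimes_AQ=0$. Indeed, if $M\otimes_AQ=0$, then $M$ is a quotient of a finite sum of shifts of modules $A/cA$ with $c$ homogeneous and regular. Otherwise some finite sum of shifts of $M$ contains a copy of $A$.

\begin{lemma}\label{lem.generic}
\begin{enumerate}
\item The largest small left submodule of the bimodule $K^iA=H^{-i}R$ is also its largest small right submodule. It is annihilated on each side by a non-zero graded ideal.
\item There is an integer $\delta\equiv g\pmod 2$ such that $K^iM$ is small if and only if $i\ne\delta$ or $M$ is small.
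\end{enumerate}
\end{lemma}
\begin{pf}
(1)
Let $T$ be the largest small left submodule. It is stable under right multiplication, so it is a bimodule that is finitely generated on each side. The Hilbert series of $T$ computes its GK-dimension on both sides, so $T$ is small as a right module. By symmetry it is the largest small right submodule. A finite set of homogeneous generators of $T$ as a right module is killed on the left by a single homogeneous regular element, and that element kills $T$. The other side is similar.

(2)
By (1), a homogeneous regular element acts injectively from the right on $(K^iA)/T$, and hence on $Q\otimes_AK^iA$. The latter is a graded left $Q$-module of finite length, so the action is bijective. Thus $Q\otimes_AK^iA$ is a graded right $Q$-module, and is therefore injective as a graded right $A$-module. It follows that for every right module $M$,
$$
Q\otimes_AK^iM\cong\uExt_A^{-i}(M,Q\otimes_AR)\cong\uHom_Q(M\otimes_AQ,\;Q\otimes_AK^iA).
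$$
Let $I$ be the set of $i$ for which $K^iA$ is not small. Because $Q$ is graded simple artinian, $K^iM$ fails to be small exactly when $i\in I$ and $M$ is not small. The same holds for left modules, with the same set $I$.

By Lemma \ref{lem.parity}(1), $I$ is not empty. Let $p$ be its least element and $q$ its greatest. In the spectral sequence for $M=A$, the term $(p,q)$ is not small. The differentials leaving it end at terms $(c,b)$ with $c<p$, and those arriving at it start at terms with $b>q$. All these terms are small, so the term $(p,q)$ is non-zero on the limit page. Hence $p=q$, and we call this integer $\delta$. Formula (\ref{eq.mult}) gives $e_g(A)=(-1)^{g-\delta}e_g(K^\delta A)$, so $g-\delta$ is even.
\end{pf}

\begin{proposition}\label{prop.prime}
If every proper graded quotient of $A$ satisfies {\rm (G)}, then {\rm (P1)} and {\rm (P2)} hold for $A$.
\end{proposition}
\begin{pf}
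Put $\omega=K^4A$. Because $R$ has no cohomology in degrees less than $-4$, we have $K^4M\cong\uHom_A(M,\omega)$ for all $M$.

Let $T$ be the largest small submodule of $\omega$. By Lemma \ref{lem.generic}(1) it is a module over a proper quotient of $A$, so it satisfies (G). Its GK-dimension is at most three, so $\uHom_A(T,\omega)=K^4T=0$. Hence $T=0$.

Suppose that $\omega\ne0$. Then $\omega$ is not small, so $\delta=4$ and $g$ is $2$ or $4$. Assume that $g=2$. Since $T=0$, right multiplication by $x$ gives an exact sequence of left modules
$$
0\to\omega(-a)\to\omega\to G\to0
$$
with $\GKdim G=1$. In the exact sequence $K^2(\omega(-a))\to K^1G\to K^1\omega$, the first term is finite dimensional and the last is zero, by Lemma \ref{lem.top}. This contradicts Proposition \ref{prop.GK1}. So $g=\delta=4$. Now (P1) holds because $\omega$ has no non-zero small submodule, and (P2) holds by Lemma \ref{lem.generic}(2).

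Suppose that $\omega=0$. Then $K^4$ vanishes on all modules. So (P1) holds and Proposition \ref{prop.K1} applies. If $g\le3$, then (P2) is automatic. Assume that $g=4$. The integer $\delta$ is even and is not $4$. Nor is it $0$, because $K^0A$ is finite dimensional. So $\GKdim K^2A=4$. Applying Lemma \ref{lem.section} to $0\to A(-a)\to A\to L\to0$ gives $\GKdim K^1L\ge3$. This contradicts Proposition \ref{prop.K1}.
\end{pf}

\subsection{The main theorem}

\begin{theorem}\label{thm.main}
Let $A$ be a graded quotient of a noetherian Artin-Schelter regular algebra. Suppose that $\GKdim A\le4$ and $H^i_\fm(A)=0$ for $i>4$. Let $M$ be a non-zero finitely generated graded left or right $A$-module, and put $r=\GKdim M$. Then
\begin{enumerate}
\item $H^i_\fm(M)=0$ for $i>r$;
\item $\GKdim H^i_\fm(M)^*\le i$ for all $i\ge 0$;
\item $H^r_\fm(M)^*$ has GK-dimension $r$, and $e_r(H^r_\fm(M)^*)=e_r(M)$;
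\item if $N$ is a graded submodule of $H^i_\fm(M)^*$, then $H^j_\fm(N)=0$ for $j>i$.
\end{enumerate}
Thus the balanced dualizing complex of $A$ is graded Auslander.
\end{theorem}
\begin{pf}
Parts (1) and (2) say that $A$ satisfies (G). The hypotheses (\ref{eq.hyp}) pass to graded quotients of $A$, because $K^i$ vanishes on all $A$-modules for $i>4$. By noetherian induction we may therefore assume that every proper graded quotient of $A$ satisfies (G).

If $A=k$ there is nothing to prove. If $A$ is prime and $A\ne k$, apply Propositions \ref{prop.prime} and \ref{prop.reduction}. If $A$ is not prime, there are non-zero graded ideals whose product is zero. Every $A$-module is then an extension of modules over proper quotients of $A$, and so satisfies (G).

Part (3) follows from (1), (2) and (\ref{eq.mult}). In (4), $\GKdim N\le i$ by (2), and we apply (1) to $N$.
\end{pf}

\section{Regular algebras and quadrics}\label{sect.appl}

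\subsection{Gorenstein algebras}
Suppose that $A$ is Artin-Schelter Gorenstein of injective dimension $d$. Then $R$ is a twist of $A$ placed in degree $-d$. So, up to a degree shift and a twist by an automorphism, $K^iM$ is $\uExt_A^{d-i}(M,A)$.

If such an $A$ satisfies (G), then parts (3) and (4) of Theorem \ref{thm.main} hold for it, with the same proof. It follows that $\GKdim A=d$, that $j(M)+\GKdim M=d$ for all $M\ne0$, and that $A$ has the Auslander property for graded modules. By \cite[Thm.~3.1]{Lev}, the Auslander property then holds for ungraded modules too.

\begin{corollary}\label{cor.gor}
Let $A$ be a graded quotient of a noetherian Artin-Schelter regular algebra, and suppose that $A$ is Artin-Schelter Gorenstein. If its injective dimension and GK-dimension are both at most four, then they are equal, and $A$ is Auslander-Gorenstein and Cohen-Macaulay.
\end{corollary}

\subsection{Regular algebras}

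\begin{corollary}\label{cor.regular}
Let $S$ be a noetherian Artin-Schelter regular algebra of global dimension $n\ge4$ with $\GKdim S\le n$. Suppose that $S$ has a regular normal sequence of $n-4$ homogeneous elements of positive degree; for $n=4$ this is no condition. Then $S$ satisfies {\rm (G)}. It is an Auslander regular, Cohen-Macaulay domain of GK-dimension $n$.
\end{corollary}
\begin{pf}
The quotient of $S$ by the sequence is Artin-Schelter Gorenstein of injective dimension four, by Rees's lemma \cite[Prop.~3.4]{Lev}. Its Hilbert series shows that its GK-dimension is at most four. By Theorem \ref{thm.main} it satisfies (G).

We next show that a graded quotient $A$ of $S$ satisfies (G) if $A/(z)$ does, where $z\in A$ is a homogeneous regular normal element of positive degree. Let $M$ be an $A$-module. The submodule of elements killed by a power of $z$ has a finite filtration by $A/(z)$-modules, so it satisfies (G). We may therefore assume that $M\ne 0$ and that $z$ acts injectively on $M$. Then $M'':=M/Mz$ satisfies (G) and has GK-dimension $\GKdim M-1$. If $K^iM\ne0$, then Lemma \ref{lem.section} shows that $K^{i-1}M''\ne0$. Hence $i\le\GKdim M$, and
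$$
\GKdim K^iM\le1+\GKdim K^{i-1}M''\le i.
$$

By induction on the length of the sequence, $S$ satisfies (G). It is thus Auslander regular and Cohen-Macaulay, and it is a domain by \cite[Thm.~4.8]{Lev}.
\end{pf}

\subsection{Quantum projective spaces}
As in \cite{SV}, $\Proj S$ is a {\sf quantum $\PP^{n-1}$} if $S$ has global dimension $n$ and Hilbert series $(1-t)^{-n}$. Corollary \ref{cor.regular} applies to every quantum $\PP^3$. In particular, condition $(*)$ of \cite{MUW} always holds.

The corollary also applies to every quantum $\PP^4$ that contains a hypersurface cut out by a regular normal element. That hypersurface may have any degree, and may be reducible or non-reduced. For example, the homogeneous coordinate ring of every non-commutative quadric threefold is Auslander-Gorenstein and Cohen-Macaulay.

\subsection{The Koszul dual}
Let $S$ be as in Corollary \ref{cor.regular}, with $H_S(t)=(1-t)^{-n}$. Then $S$ is Koszul, and $E:=S^!$ is a finite dimensional Frobenius algebra. We write $\cO$ for the image of $S$ in $\qgr S$.

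We use Buchweitz's duality, as in \cite[Thm.~3.2]{SV}, with the finite dimensional algebra now playing the part of the Gorenstein ring. In this form it is the non-commutative BGG correspondence of \cite{J}. It is a duality $B$ from the stable category of graded $E$-modules to $\sD^b(\qgr S)$ such that
$$
Bk\cong\cO,\qquad B(N[1])\cong(BN)[-1],\qquad B(N(1))\cong(BN)(1)[-1].
$$
Over a general Frobenius algebra the two ends of a complete resolution can grow at different rates \cite{JS}. This does not happen over $E$.

\begin{corollary}
Let $T_\bullet$ be the minimal complete resolution of a non-projective graded $E$-module $N$. There are an integer $r$ with $1\le r\le n$ and a constant $c>0$ such that $\rank T_i\sim c|i|^{r-1}$, both as $i\to\infty$ and as $i\to-\infty$.
\end{corollary}
\begin{pf}
Put $\cF=BN$. The rank of $T_i$ is the sum over $j$ of the dimensions of the spaces of stable maps $N\to k(-j)[i]$. Applying $B$ gives
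$$
\rank T_i=\sum_p\dim\HH^p(\cF(i-p)).
$$
Represent the finitely many non-zero cohomology objects of $\cF$ by modules $M_q$. Let $r$ be the largest of their GK-dimensions, and put $c=\sum_qe_r(M_q)/(r-1)!$. Every Hilbert function over $S$ is eventually a polynomial.

For $j\gg0$, $\HH^p(\cF(j))\cong(M_p)_j$. This gives the result as $i\to\infty$.

For $j\ll0$, the term of the hypercohomology spectral sequence coming from $H^b$ of $M_q(j)$ is dual to $(K^{b+1}M_q)_{-j}$ \cite[Prop.~7.2]{AZ}. By (G), this term vanishes for $b\ge r$ and has dimension $o(|j|^{r-1})$ for $b<r-1$. By (\ref{eq.mult}), the terms with $b=r-1$ have dimension $e_r(M_q)|j|^{r-1}/(r-1)!+o(|j|^{r-1})$. Every differential changes $b$, so none affects these leading terms. This gives the result as $i\to-\infty$.
\end{pf}

\subsection{}\label{sect.five}
Proposition \ref{prop.GK1} holds in every dimension. The bound on the dimension matters most in Lemma \ref{lem.critical}, where the test module $A/xA$ must be no larger than the critical module being tested.

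For a quantum $\PP^4$ with no normal element, parity allows a Cohen-Macaulay module of depth one and GK-dimension three. It also allows one of depth two and GK-dimension four. We have not been able to exclude either of these.

\end{document}
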